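\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Uniform localization for monotone potentials]{UNIFORM LOCALIZATION AT ALL COUPLINGS FOR MONOTONE QUASI-PERIODIC OPERATORS WITH LONG RANGE INTERACTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anderson localization, monotone potentials, the Maryland model, long range operators, Lyapunov exponent.}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{abstract}
We prove that one-dimensional quasi-periodic operators with a Lipschitz monotone potential and long range interactions are uniformly localized at every coupling and every phase. The interaction may decay exponentially or polynomially, and the arithmetic conditions on the frequency are essentially optimal. In the nearest neighbor case, we also show that the Lyapunov exponent is bounded away from zero at all energies, for every coupling and every irrational frequency.
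\end{abstract}

\maketitle

\section{Introduction and main results}

A particle in a one-dimensional quasi-periodic medium is described by an operator
\begin{equation}\label{H}
H(x)=v(x+n\omega)\delta_{nn'}+\epsilon S_\phi,\qquad S_\phi(n,n')=\hat\phi(n-n'),
\end{equation}
on $\ell^2(\Z)$. Here $v$ and $\phi$ are real functions on $\T=\R/\Z$, the frequency $\omega$ is irrational and $x$ is the phase. The Schr\"odinger case is $S_\phi=\Delta$, the nearest neighbor Laplacian. The basic question is whether Anderson localization holds, that is, whether $H(x)$ has a basis of exponentially decaying eigenfunctions.

For nonconstant analytic $v$, small $\epsilon$ and almost all $\omega$, localization was proved by Bourgain and Goldstein \cite{BG} in the Schr\"odinger case and by Bourgain \cite{B05} for analytic $\phi$. The almost Mathieu operator shows that $\epsilon$ has to be small in these theorems.

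The Maryland model $v(x)=\tan\pi x$ of Grempel, Fishman and Prange \cite{GFP} behaves differently. It can be solved explicitly, and for Diophantine $\omega$ it is localized at every coupling; see Simon \cite{Si}, and Figotin and Pastur \cite{FP}, who allow long range interactions. Bellissard, Lima and Scoppola \cite{BLS} treated a class of meromorphic potentials at small $\epsilon$ by a KAM scheme. Shi and Yuan \cite{SY} used Green's function estimates to prove localization for the long range Maryland model, for almost all $\omega$ and all $\epsilon$ below a threshold independent of $\omega$.

One would like to know how much of this is due to the explicit solution, and how much to the monotonicity of the tangent. We call a $1$-periodic function $v:\R\to[-\infty,\infty)$ \emph{Lipschitz monotone} if it is finite on $(0,1)$ and, for some $\gamma>0$,
\begin{equation}\label{mon}
v(y)-v(x)\geq\gamma(y-x),\qquad 0\le x<y<1 .
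\end{equation}
Examples are $\tan\pi(x-\frac12)$ and the fractional part $\{x\}$. Neither continuity nor boundedness is required. A phase $x$ is \emph{admissible} if all $v(x+n\omega)$ are finite, that is, if $H(x)$ is defined.

In the Schr\"odinger case, Jitomirskaya and Kachkovskiy \cite{JK19} proved localization for bounded potentials of this type at all couplings, for Diophantine $\omega$ and almost every $x$. Kachkovskiy \cite{K} extended this to unbounded potentials. Let $q_j$ be the continued fraction denominators of $\omega$, and
\[
\beta(\omega)=\limsup_{j\to\infty}\frac{\log q_{j+1}}{q_j}.
\]
The sharp result \cite{JK24} gives localization on the set where the Lyapunov exponent $L(E)$ exceeds $\beta(\omega)$. Recently, Jitomirskaya, Levi and Stoiber \cite{JLS} extended it to potentials with flat pieces. These works rely on the positivity of $L(E)$, which at general coupling is known only for almost every $E$ \cite{DK,SS}. The possible zeros of $L$ are the reason why a null set of phases has to be excluded, as is pointed out in \cite{JLS}.

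In the long range case, the results for general monotone potentials that we know of all require small $\epsilon$. Perturbative methods on $\Z^d$ were developed by Kachkovskiy, Parnovski and Shterenberg \cite{KPS} and by Cao, Shi and Zhang \cite{CSZ}. Power-law interactions were treated by Shi \cite{Sh} and, for all Lipschitz monotone $v$, by Cao, Shi and Wang \cite{CSW}. On $\Z$, Cao \cite{Cao} recently proved uniform localization for exponentially decaying interactions under an explicit non-perturbative smallness condition on $\epsilon$.

In this paper we remove both the smallness condition and the exceptional phases. Let $\chi_I$ denote multiplication by the indicator of $I\subset\Z$.

\begin{thm}\label{main}
Let $v$ be Lipschitz monotone and let $\epsilon\in\R$ be arbitrary. Assume one of the following:
\begin{itemize}
\item[(E)] $|\hat\phi(l)|\le Ce^{-\rho|l|}$ for some $\rho>0$, and $\beta(\omega)=0$;
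\item[(P)] $\sum_l|l|^s|\hat\phi(l)|<\infty$, and $\|k\omega\|\ge c|k|^{-\tau}$ for all $k\ne0$, where $s>\tau\ge1$.
\end{itemize}
Then there are $C,c>0$ such that, with
\[
D(R)=Ce^{-cR}\ \text{ in case {\rm(E)}},\qquad D(R)=CR^{\tau-s}\ \text{ in case {\rm(P)}},
\]
the following holds for every admissible $x$, every $n\in\Z$ and every $R\geq1$.
\begin{itemize}
\item[(i)] For every Borel function $F$ with $|F|\le1$,
\begin{equation}\label{dyn}
\|\chi_{(-\infty,n]}F(H(x))\chi_{[n+R,\infty)}\|\le D(R).
\end{equation}
\item[(ii)] $H(x)$ has simple pure point spectrum. Its eigenfunctions can be arranged in an orthonormal basis $(\psi_n)_{n\in\Z}$ with
\begin{equation}\label{ule}
\Big(\sum_{|m-n|\ge R}|\psi_n(m)|^2\Big)^{1/2}\le D(R).
\end{equation}
\end{itemize}
\end{thm}

Taking $F(E)=e^{-itE}$ gives dynamical localization, uniformly in time, phase and position. For almost every $\omega$, condition (P) holds whenever $|\hat\phi(l)|\le C|l|^{-r}$ with $r>2$. To our knowledge, the theorem is new even for $\Delta+\lambda\{x+n\omega\}$ with small $\lambda$.

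The condition $\beta(\omega)=0$ is necessary for a result at all couplings: if $\beta(\omega)>0$ and $\epsilon$ is large, the Maryland model has singular continuous spectrum for almost every phase \cite{JL}. In case (P), the theorem is false for $s<\tau$; see Proposition \ref{sharp}. Our constants come from a compactness argument and are not effective. We also note that, for small $\epsilon$, \cite{Cao} covers H\"older monotone $v$ and some $\omega$ with $\beta(\omega)>0$, while \cite{CSW} needs only $|\hat\phi(l)|\le C|l|^{-r}$ with $r>\tau$. Theorem \ref{main} does not contain these cases.

The main step is the following theorem, which needs no arithmetic condition. Let $(Xu)(n)=nu(n)$.

\begin{thm}\label{ball}
Let $v$ be Lipschitz monotone, $\omega$ irrational, $\epsilon\in\R$ and $\sum_l|l||\hat\phi(l)|<\infty$. Then, with the supremum taken over admissible phases,
\[
\lim_{t\to\infty}\ \frac1t\sup_x\big\|e^{itH(x)}Xe^{-itH(x)}-X\big\|=0 .
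\]
\end{thm}

It also shows that the Lyapunov exponent has no zeros.

\begin{thm}\label{lyap}
Let $v$ be Lipschitz monotone with $\log(1+|v|)\in L^1(\T)$, and let $\omega$ be irrational. Then the Lyapunov exponent of $v(x+n\omega)\delta_{nn'}+\Delta$ satisfies $\inf_{E\in\R}L(E)>0$.
\end{thm}

For large $\epsilon$ and long range $\phi$, there is neither a small parameter nor a transfer matrix. We work instead with the largest velocity $\nu$ that an approximate eigenfunction can have. If we close an interval of length $q=q_j$ into a ring, monotonicity forces the eigenvalues to be $\gamma/2q$ apart, whatever the interaction. As a result, the Bloch waves of large rings have velocity at most
\[
\nu\tanh(4\pi\nu/\gamma)+o(1).
\]
On the other hand, if $\nu>0$, there is a stationary vector-valued solution which moves with velocity exactly $\nu$. It can be closed into Bloch waves with a negligible error. Hence $\nu=0$.

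This provides the missing small parameter. A wave packet travels only a distance $o(q)$ in the time of order $q$ which is needed to resolve the eigenvalues of the ring. So the eigenvectors of the ring are localized. We then correct the indicator of a half-line, scale by scale, to an operator which commutes with $H(x)$, and \eqref{dyn} follows. The separation of eigenvalues is a version of an argument in \cite{JK19}. The idea of comparing the level spacing with the sensitivity to boundary conditions goes back to Edwards and Thouless \cite{ET}.

The paper is organized as follows. Section 2 contains two estimates for periodic approximants. Theorem \ref{ball} is proved in Section 3. In Section 4 we derive propagation estimates and Theorem \ref{lyap}. Section 5 constructs the almost invariant half-line operators, and Section 6 completes the proof of Theorem \ref{main}.

Our notation is as follows. Throughout, $v$ satisfies \eqref{mon}, $\omega$ is irrational and phases are admissible. We write
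\[
S=\epsilon S_\phi,\qquad a_l=\epsilon\hat\phi(l),\qquad \m=\sum_l|l||a_l|<\infty .
\]
The velocity operator is $J=i[S,X]$, so that $J(n,n')=-i(n-n')a_{n-n'}$ and $\|J\|\le\m$. The standard basis is $(e_n)$, inner products are linear in the second argument, and $\|y\|=\mathrm{dist}(y,\Z)$ for $y\in\R$. \emph{Covariance} is the fact that $H(x+\omega)$ is a translate of $H(x)$. The letter $q$ denotes a denominator $q_j$ with $j\ge2$, and
\[
g=\frac{\gamma}{2q}.
\]
The residue of $n$ modulo $q$ in $[0,q)$ is $[n]$. Constants $C,c>0$ may change from line to line and never depend on $x$. We fix a Schwartz function $\zeta$ with
\begin{equation}\label{zeta}
\int\zeta(t)\,dt=1,\qquad \int\zeta(t)e^{it\lambda}dt=0\quad\text{for }|\lambda|\ge\tfrac12 .
\end{equation}

\section{Two estimates for periodic approximants}

This section collects the consequences of monotonicity that we need. Recall that if $p/q$ is a convergent of $\omega$, then
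\begin{equation}\label{cf}
|q\omega-p|<\frac1q,\qquad \|k\omega\|>\frac1{2q}\quad\text{for }0<|k|<q.
\end{equation}
A matrix indexed by $q$ consecutive integers is \emph{circulant} if its $(n,n')$ entry depends only on $n-n'$ modulo $q$.

\begin{lem}\label{gap}
Let $\Lambda$ be an interval of $q$ integers and $Z$ a Hermitian circulant matrix on $\Lambda$. Then the eigenvalues $\lambda_1\le\dots\le\lambda_q$ of $Z+\mathrm{diag}_{n\in\Lambda}\,v(x+n\omega)$ satisfy $\lambda_{j+1}-\lambda_j\ge g$.
\end{lem}

\begin{proof}
We may assume $\Lambda=[0,q)$. Let $V(n)=v(x+[n]\omega)$. For $n\in\Lambda$, the numbers $n\omega-np/q$ have the same sign and modulus less than $1/q$. So the points $x+n\omega$ have the same cyclic order on $\T$ as the points $np/q$. If $mp\equiv1\pmod q$, the successor of $x+n\omega$ is therefore $x+[n+m]\omega$. By \eqref{mon} and \eqref{cf},
\[
V(n+m)\ge V(n)+g
\]
for all $n\in\Lambda$ except the site $n_*$ at which $\{x+n\omega\}$ is largest.

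Since $Z$ is circulant, $Z+V(\cdot+m)$ is unitarily equivalent to $Z+V$. Hence its quadratic form is at most $\lambda_{j+1}\|u\|^2$ on a subspace of dimension $j+1$. On the vectors of this subspace with $u(n_*)=0$, the form of $Z+V$ is at most $(\lambda_{j+1}-g)\|u\|^2$. The min-max principle gives $\lambda_j\le\lambda_{j+1}-g$.
\end{proof}

Consider the $q$-periodic operator
\[
H^{\rm per}_q(x)=v(x+[n]\omega)\delta_{nn'}+S
\]
on $\ell^2(\Z)$. On Bloch waves $e^{ikn}u(n)$, with $u$ of period $q$, it acts by the matrix
\[
H_q(x,k)(n,n')=v(x+n\omega)\delta_{nn'}+\sum_{l\equiv n-n'\ ({\rm mod}\ q)}a_le^{-ikl},\qquad n,n'\in[0,q).
\]
In the same way $J$ acts by $J_q(k)=\partial_kH_q(x,k)$. We have $\|J_q(k)\|\le\m$, and $J_q(k)$ is uniformly continuous in $k$, uniformly in $q$. The matrices $H_q(x,k)$ and $H_q(x,k+2\pi/q)$ are conjugate by a diagonal unitary matrix. Lemma \ref{gap} applies to them for every $k$.

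The next estimate will be used at the sites near the junction of the ring.

\begin{lem}\label{weg}
Let $E\in\R$, $n\in[0,q)$ and $b_n(x)=\sup_k\|(H_q(x,k)-E-ig)^{-1}e_n\|$. Then
\[
\int_\T b_n(x)^2dx\le Cq,\qquad C=C(\gamma,\m).
\]
\end{lem}

\begin{proof}
Let $G(x)=(H_q(x,0)-E-ig)^{-1}$. The supremum may be restricted to $|k|\le\pi/q$, where $\|H_q(x,k)-H_q(x,0)\|\le\pi\m/q$. By the resolvent identity,
\[
b_n(x)^2\le C\|G(x)e_n\|^2=Cg^{-1}\,\mathrm{Im}\,G(x)(n,n).
\]
So it suffices to bound $\alpha_n=\int_\T\mathrm{Im}\,G(x)(n,n)\,dx$ by a constant. By Lemma \ref{gap}, $\mathrm{Im}\,\mathrm{Tr}\,G(x)\le5/g$. Hence $\min_n\alpha_n\le10/\gamma$.

Fix $x$. Let $H_y$ be obtained from $H_q(x,0)$ by replacing the potential at the site $0$ by $y\in\R$. Put
\[
G_y=(H_y-E-ig)^{-1},\qquad h(y)=\mathrm{Tr}\arctan\frac{H_y-E}{g}.
\]
Denoting the trace norm by $\|\cdot\|_{\rm tr}$, we have
\[
h'(y)=\mathrm{Im}\,G_y(0,0)=g\|G_ye_0\|^2=g\|\partial_yG_y\|_{\rm tr}.
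\]
By the rank one perturbation formula, $G_y$ has the same limit at $y=\pm\infty$, and $G_y(0,0)=(y+G_0(0,0)^{-1})^{-1}$. The latter gives $h(+\infty)-h(-\infty)=\pi$. Thus $G_y$ describes a closed curve of length $\pi/g$ in the trace norm, and $h/g$ is its arclength.

Let $d=q\omega-p$ and $G^+(x)=G_{v(x+d)}$. The matrix $H_{v(x+d)}$ is a cyclic shift of $H_q(x+\omega,0)$. Hence
\begin{equation}\label{shift}
G^+(x)([n+1],[n+1])=G(x+\omega)(n,n),\qquad h(v(x+d))=\vartheta(x+\omega),
\end{equation}
where $\vartheta(x)=\mathrm{Tr}\arctan\big((H_q(x,0)-E)/g\big)$ is a bounded function on $\T$. Suppose $d>0$. We follow the curve in the positive direction from $y=v(x)$ to $y=v(x+d)$, passing through $\infty$ if $\lfloor x+d\rfloor\ne\lfloor x\rfloor$. This gives
\[
g\|G^+(x)-G(x)\|_{\rm tr}\le\vartheta(x+\omega)-\vartheta(x)+\pi(\lfloor x+d\rfloor-\lfloor x\rfloor).
\]
For $d<0$, the same holds with the sign of the right side reversed. In both cases the right side has integral $\pi|d|$. By \eqref{shift},
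\[
\sum_{n=0}^{q-1}|\alpha_n-\alpha_{[n+1]}|\le\int_\T\|G^+(x)-G(x)\|_{\rm tr}\,dx\le\frac{\pi|d|}{g}\le\frac{2\pi}{\gamma}.
\]
Therefore $\alpha_n\le17/\gamma$ for all $n$.
\end{proof}

\section{Absence of ballistic motion}

The goal of this section is Theorem \ref{ball}. Define the \emph{maximal velocity} $\nu\in[0,\m]$ as the infimum of the numbers $\nu'\ge0$ for which there is $C'>0$ such that
\begin{equation}\label{nu}
|\la u,Ju\ra|\le\nu'\|u\|^2+C'\|(H(x)-E)u\|^2
\end{equation}
for all $x$, all $E\in\R$ and all finitely supported $u$.

\begin{prop}\label{zero}
We have $\nu=0$.
\end{prop}

We first show that the Bloch waves of the approximants are slower than $\nu$ by a definite factor.

\begin{lem}\label{slow}
Assume that $v$ is continuous at every point $x+n\omega$, and let $\lambda_j(k)$ be the eigenvalues of $H_q(x,k)$. Then
\[
\limsup_{q\to\infty}\ \max_{j,k}|\lambda_j'(k)|\le\nu\tanh\frac{4\pi\nu}{\gamma}.
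\]
\end{lem}

\begin{proof}
Fix $\nu<\nu'<\nu''<\nu_1<\nu_2$, and let $C'$ be as in \eqref{nu}. We begin by transferring \eqref{nu} to $H^{\rm per}=H_q^{\rm per}(x)$.

Fix an integer $\ell$ and let $\pi_m=\ell^{-1/2}\chi_{[m,m+\ell)}$. For $q>\ell$, the interval $[m,m+\ell)$ can be moved by a multiple of $q$ into $[0,q)$ or into $(-\ell,\ell)$. On $[0,q)$ the potentials of $H^{\rm per}$ and $H(x)$ coincide. On $(-\ell,\ell)$ they differ by $o(1)$ as $q\to\infty$, since $\|q\omega\|\to0$. So \eqref{nu} gives, uniformly in $m$ and $E$,
\[
|\la\pi_mu,J\pi_mu\ra|\le(\nu'+o(1))\|\pi_mu\|^2+3C'\|\pi_m(H^{\rm per}-E)u\|^2+3C'\|[S,\pi_m]u\|^2 .
\]
Since $\sum_m\pi_m(n)\pi_m(n')=(1-|n-n'|/\ell)_+$, we have
\[
\Big\|J-\sum_m\pi_mJ\pi_m\Big\|\le\sum_l|l||a_l|\min\Big(1,\frac{|l|}{\ell}\Big),\qquad
\sum_m\|[S,\pi_m]u\|^2\le\frac{2\m^2}{\ell}\|u\|^2 .
\]
We sum over $m$, taking first $\ell$ and then $q$ large, and obtain
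\[
\pm J\le\nu''+3C'(H^{\rm per}-E)^2\qquad\text{for all }E\in\R.
\]
This inequality between periodic operators passes to their Bloch matrices for almost every $k$, and then for every $k$ by continuity. Choose $\eta>0$ with $\nu''+3C'\eta^2\le\nu_1$. If $q$ is large and $P$ is the spectral projection of $H_q(x,k)$ on an interval of length $2\eta$, then
\begin{equation}\label{PJP}
\|PJ_q(k)P\|\le\nu_1.
\end{equation}

By Lemma \ref{gap} the eigenvalues are simple. So they and the normalized eigenvectors $f_j(k)$ can be taken $C^1$ in $k$, and $\lambda_j'=\la f_j,J_qf_j\ra$. Fix $j$ and $k_1$. As $\lambda_j$ has period $2\pi/q$, it has a critical point $k_0$ with $|k_1-k_0|\le\pi/q$. For $|k-k_0|\le\pi/q$ put
\[
w(k)=\la f_j(k),J_q(k_0)f_j(k)\ra .
\]
Then $w(k_0)=0$. Moreover $\|J_q(k)-J_q(k_0)\|=o(1)$, so $w=\lambda_j'+o(1)$, uniformly as $q\to\infty$. First order perturbation theory gives
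\[
|w'(k)|\le2\sum_{j'\ne j}\frac{|\la f_{j'},J_q(k)f_j\ra|\,|\la f_{j'},J_q(k_0)f_j\ra|}{|\lambda_{j'}-\lambda_j|}.
\]
The terms with $|\lambda_{j'}-\lambda_j|>\eta$ contribute at most $2\m^2/\eta$. For the other terms the denominator is at least $g$, and \eqref{PJP} gives
\[
\sum_{0<|\lambda_{j'}-\lambda_j|\le\eta}|\la f_{j'},J_q(k)f_j\ra|^2\le\nu_1^2-\lambda_j'(k)^2 .
\]
Hence, for large $q$, we have $|w|<\nu_2$ and
\[
|w'|\le\frac2g\big(\nu_1^2-w^2+o(1)\big)+\frac{2\m^2}{\eta}\le\frac{4q}{\gamma}(\nu_2^2-w^2).
\]
So the derivative of $\mathrm{artanh}(w/\nu_2)$ is bounded by $4q\nu_2/\gamma$, and $|w(k_1)|\le\nu_2\tanh(4\pi\nu_2/\gamma)$. Since $\nu_2>\nu$ is arbitrary, the lemma follows.
\end{proof}

Next we construct a solution which moves at the maximal velocity.

\begin{lem}\label{wave}
Assume $\nu>0$. Then there are $E\in\R$ and, for almost every $x$, a sequence $(\Psi_x(n))_{n\in\Z}$ in a Hilbert space with the following properties. The functions $K_x(m,n)=\la\Psi_x(m),\Psi_x(n)\ra$ are measurable in $x$, and
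\begin{gather}
K_{x+\omega}(m,n)=K_x(m+1,n+1),\qquad\int_\T K_x(0,0)\,dx\le1,\label{stat}\\
(H(x)-E)\Psi_x=0,\qquad\Big|\int_\T\la\Psi_x(0),(J\Psi_x)(0)\ra\,dx\Big|=\nu.\label{fast}
\end{gather}
\end{lem}

By \eqref{stat}, the series defining $S\Psi_x$ and $J\Psi_x$ converge absolutely for almost every $x$.

\begin{proof}
For large $j$, \eqref{nu} fails with $\nu'=\nu-1/j$ and $C'=j$. This gives $x_j$, $E_j$ and finitely supported unit vectors $u_j$ such that, along a subsequence,
\[
\|(H(x_j)-E_j)u_j\|\to0,\qquad\la u_j,Ju_j\ra\to\pm\nu .
\]
Define complex measures on $\T$, of total variation at most $1$, by
\[
\mu_j^{m,n}=\sum_{y\in\Z}\overline{u_j(y+m)}\,u_j(y+n)\,\delta_{x_j+y\omega}.
\]
We may assume that $\mu_j^{m,n}\to\mu^{m,n}$ weakly for all $m,n$. The matrix of measures $(\mu^{m,n})$ is positive semidefinite, $|\mu^{m,n}|\le\mu^{m,m}+\mu^{n,n}$, and $\mu^{m+1,n+1}(B)=\mu^{m,n}(B+\omega)$ for Borel sets $B$. Let $K_x(m,n)$ be the density of the absolutely continuous part of $\mu^{m,n}$. For almost every $x$ the matrix $K_x$ is positive semidefinite, so it is the Gram matrix of a sequence $\Psi_x$. This gives \eqref{stat}.

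We show that the singular parts carry no current. The current of $u_j$ between $y$ and $y+1$ is
\[
I_j(y)=\la u_j,i[S,\chi_{(y,\infty)}]u_j\ra=\sum_{m,n}c_{mn}\overline{u_j(y+m)}\,u_j(y+n),
\]
where $c_{mn}=ia_{m-n}(1_{n>0}-1_{m>0})$. Note that
\begin{equation}\label{cmn}
\sum_{m,n}|c_{mn}|=\m,\qquad\sum_{m-n=l}c_{mn}=-ila_l .
\end{equation}
Hence $\sum_yI_j(y)=\la u_j,Ju_j\ra$. Also $I_j(y-1)-I_j(y)=\la u_j,i[H(x_j)-E_j,\chi_{\{y\}}]u_j\ra$, so
\[
\sum_y|I_j(y-1)-I_j(y)|\le2\|(H(x_j)-E_j)u_j\|\to0 .
\]
Therefore the weak limit of the measures $\sum_yI_j(y)\delta_{x_j+y\omega}$ has total mass $\pm\nu$ and is invariant under the rotation by $\omega$. Since $\omega$ is irrational,
\begin{equation}\label{current}
\sum_{m,n}c_{mn}\mu^{m,n}=\pm\nu\,dx .
\end{equation}
Taking absolutely continuous parts, we get $\sum c_{mn}K_x(m,n)=\pm\nu$ almost everywhere. We integrate this and use \eqref{stat}, \eqref{cmn} to obtain the second identity in \eqref{fast}.

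The energies $E_j$ are bounded. Indeed, $\int|v-E_j|^2d\mu_j^{0,0}\le(\|S\|+1)^2$ for large $j$, and $v$ is bounded on compact subsets of $(0,1)$. If $|E_j|\to\infty$ along a subsequence, then $\mu^{0,0}$ is carried by $\{0\}$. All $\mu^{m,n}$ are then atomic, which contradicts \eqref{current}. So we may assume $E_j\to E$.

The measure $\sum_la_l\mu_j^{m,n-l}+(v(\cdot+n\omega)-E_j)\mu_j^{m,n}$ has total variation at most $\|(H(x_j)-E_j)u_j\|$. Thus $v(\cdot+n\omega)\mu_j^{m,n}$ converges weakly to
\[
\tilde\mu=E\mu^{m,n}-\sum_la_l\mu^{m,n-l}.
\]
Let $I$ be an open arc on which $v(\cdot+n\omega)$ is bounded, and let $z\in\R$. Testing against continuous functions supported in $I$, we find
\[
|\tilde\mu-z\mu^{m,n}|\le\sup_I|v(\cdot+n\omega)-z|\,(\mu^{m,m}+\mu^{n,n})\quad\text{on }I.
\]
The same inequality holds almost everywhere on $I$ for the densities. We use it for rational $z$ and arcs with rational endpoints. As $v$ is continuous outside a countable set, the absolutely continuous part of $\tilde\mu$ has density $v(x+n\omega)K_x(m,n)$. This means that $((H(x)-E)\Psi_x)(n)$ is orthogonal to every $\Psi_x(m)$. It lies in their closed span, so it vanishes.
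\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Suppose $\nu>0$, and take $E$ and $\Psi=\Psi_x$ from Lemma \ref{wave}. We will close $\Psi$ into a superposition of Bloch waves. Below, $\|\cdot\|_{L^p}$ refers to the variable $x$.

For an integer $\ell$ let $\Gamma(x)=(K_x(m,n))_{-\ell\le m,n<\ell}$ and
\[
d(x)=\|\Gamma(x+q\omega)^{1/2}-\Gamma(x)^{1/2}\| .
\]
The entries of $\Gamma^{1/2}$ belong to $L^2(\T)$, and translations are continuous in $L^2$. So we can let $\ell=\ell(q)<q$ tend to infinity slowly enough that $\|d\|_{L^2}\to0$ as $q\to\infty$.

Let $\mathcal K$ be a finite-dimensional Hilbert space of dimension at least $2\ell$ which contains $\Psi(n)$ for $-\ell\le n<q+\ell$. Consider the maps $e_n\mapsto\Psi(n)$ and $e_n\mapsto\Psi(n+q)$ from $\ell^2([-\ell,\ell))$ to $\mathcal K$. By \eqref{stat} and the polar decomposition, they have the form $Y\Gamma(x)^{1/2}$ and $Y'\Gamma(x+q\omega)^{1/2}$, with isometries $Y,Y'$. Choose a unitary $U$ on $\mathcal K$ with $UY=Y'$. Then
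\[
\|U\Psi(n)-\Psi(n+q)\|\le d(x),\qquad-\ell\le n<\ell .
\]
Define $\Phi(n+jq)=U^j\Psi(n)$ for $n\in[0,q)$ and $j\in\Z$. Then $\|\Phi(m)-\Psi(m)\|\le d_m(x)$, where
\[
d_m(x)=\begin{cases}0,&m\in[0,q),\\ d(x),&m\in[-\ell,0)\cup[q,q+\ell),\\ \|\Psi_x(m)\|+\|\Psi_x([m])\|,&\text{otherwise.}\end{cases}
\]
For large $q$ we have $\|d_m\|_{L^2}\le2$ for all $m$. Only these majorants will be integrated, so $U$ need not be measurable in $x$.

For $n\in[0,q)$ we have $((H^{\rm per}_q(x)-E)\Phi)(n)=(S(\Phi-\Psi))(n)$. The norm of this vector is at most
\[
r_n(x)=\sum_l|a_l|d_{n-l}(x).
\]
For given $l$, at most $\min(|l|,q)$ sites $n\in[0,q)$ have $n-l\notin[0,q)$. Moreover $n-l\notin[-\ell,q+\ell)$ implies $|l|>\ell$. Therefore
\begin{gather}
\sum_{n=0}^{q-1}\|r_n\|_{L^2}\le\m\|d\|_{L^2}+2\sum_{|l|>\ell}|l||a_l|\to0,\label{res}\\
\frac1q\sum_{n=0}^{q-1}\sum_l|l||a_l|\,\|d_{n-l}\|_{L^2}\le2\sum_l|l||a_l|\min\Big(\frac{|l|}q,1\Big)\to0.\label{res2}
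\end{gather}

Choose an orthonormal basis of eigenvectors of $U$, with eigenvalues $e^{iqk_\alpha}$. The components of $\Phi(n)$ in this basis are Bloch waves $e^{ik_\alpha n}u_\alpha(n)$. Write $u_\alpha=u_\alpha'+u_\alpha''$, where $u'_\alpha$ is the projection of $u_\alpha$ to the spectral subspace of $H_q(x,k_\alpha)$ for $(E-g/2,E+g/2)$. By Lemma \ref{gap}, $u'_\alpha$ is a multiple of a single eigenvector. If $|\lambda-E|\ge g/2$, then $|\lambda-E-ig|\le3|\lambda-E|$. Hence, with $z_\alpha=(H_q(x,k_\alpha)-E)u_\alpha$,
\[
\|u''_\alpha\|\le3\|(H_q(x,k_\alpha)-E-ig)^{-1}z_\alpha\|\le3\sum_{n=0}^{q-1}b_n(x)|z_\alpha(n)| .
\]
Since $\sum_\alpha|z_\alpha(n)|^2\le r_n(x)^2$, Minkowski's inequality gives
\begin{equation}\label{err}
\Big(\frac1q\sum_\alpha\|u''_\alpha\|^2\Big)^{1/2}\le\frac3{\sqrt q}\sum_{n=0}^{q-1}b_n(x)r_n(x).
\end{equation}
By Lemma \ref{weg} and \eqref{res}, the right side tends to $0$ in $L^1$.

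Next, we have
\[
\sum_\alpha\|u_\alpha\|^2=\sum_{n=0}^{q-1}\|\Psi(n)\|^2,\qquad
\sum_\alpha\la u_\alpha,J_q(k_\alpha)u_\alpha\ra=\sum_{n=0}^{q-1}\la\Psi(n),(J\Phi)(n)\ra .
\]
By \eqref{res2}, replacing $J\Phi$ by $J\Psi$ in the last sum causes an error which has a majorant of $L^1$ norm $o(q)$. After this replacement, both right sides are Birkhoff sums of integrable functions. We apply the ergodic theorem and pass to a subsequence of denominators. For almost every $x$,
\[
\lim\frac1q\sum_\alpha\|u_\alpha\|^2\le1,\qquad\frac1q\sum_\alpha\|u''_\alpha\|^2\to0,\qquad\frac1q\Big|\sum_\alpha\la u_\alpha,J_q(k_\alpha)u_\alpha\ra\Big|\to\nu .
\]
Fix such an $x$ to which Lemma \ref{slow} also applies. We have
\[
|\la u_\alpha,J_q(k_\alpha)u_\alpha\ra|\le\max_{j,k}|\lambda_j'(k)|\,\|u_\alpha\|^2+2\m\|u_\alpha\|\|u''_\alpha\| .
\]
Summing over $\alpha$ and dividing by $q$, we obtain $\nu\le\nu\tanh(4\pi\nu/\gamma)$ in the limit. This is impossible for $\nu>0$.
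\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Write $H=H(x)$ and $B(t)=e^{itH}Be^{-itH}$. Since $X(t)-X=\int_0^tJ(t')dt'$, we have to show that
\begin{equation}\label{avg}
\sup_x\Big\|\int_0^tJ(t')\,dt'\Big\|=o(t),\qquad t\to\infty .
\end{equation}
Let $P_I$ be the spectral projections of $H$. Finitely supported vectors form a core for $H$, so \eqref{nu} extends to its domain. By Proposition \ref{zero},
\[
\nu(\eta):=\sup_x\sup_{|I|\le2\eta}\|P_IJP_I\|\to0\qquad\text{as }\eta\to0,
\]
where $I$ runs over intervals. Let $J_\eta=\int\eta\zeta(\eta t)J(t)\,dt$ and $I_j=[j\eta,(j+1)\eta)$. By \eqref{zeta}, $P_{I_j}J_\eta P_{I_{j'}}=0$ for $|j-j'|\ge2$. (If $J$ is replaced by a finite rank operator, this follows from the spectral theorem, and $J$ is a bounded strong limit of such operators.) The remaining blocks have norm at most $C\nu(\eta)$, so $\|J_\eta\|\le C\nu(\eta)$. Finally,
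\[
\Big\|\int_0^t(J(t')-J_\eta(t'))\,dt'\Big\|\le2\m\int\eta|\zeta(\eta t')||t'|\,dt'\le\frac C\eta .
\]
So the left side of \eqref{avg} is at most $C\nu(\eta)t+C/\eta$ for every $\eta>0$.
\end{proof}

\section{Propagation estimates}

We now turn Theorem \ref{ball} into pointwise bounds on the evolution. Let $S^r$, $J^r$, $H^r$ be obtained from $S$, $J$, $H=H(x)$ by deleting the $a_l$ with $|l|>r$. Put
\[
T(r)=\sum_{|l|>r}|a_l|,\qquad\text{so that }\|H-H^r\|\le T(r).
\]
The first lemma is a Combes--Thomas argument \cite{CT} with an arbitrarily small velocity.

\begin{lem}\label{CTl}
For every $\sigma\in(0,1)$ there are $r_0,\kappa_0>0$ with the following property. If $r\ge r_0$, $0<\kappa\le\kappa_0$ and
\begin{equation}\label{kap}
\sum_{|l|\le r}|a_l|(e^{\kappa|l|}-1-\kappa|l|)\le\frac{\sigma\kappa}4,
\end{equation}
then, for all $x,t,m,n$,
\[
|e^{-itH^r}(m,n)|\le2e^{\kappa(\sigma|t|-|m-n|)} .
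\]
\end{lem}

\begin{proof}
By \eqref{avg}, there is $t_0>0$ with $\|\int_0^{t_0}J(t)dt\|\le\sigma t_0/8$ for all $x$. Since $\|H-H^r\|$ and $\|J-J^r\|$ tend to $0$, there is $r_0$ such that
\[
\Big\|\int_0^{\pm t_0}e^{itH^r}J^re^{-itH^r}dt\Big\|\le\frac{\sigma t_0}4,\qquad r\ge r_0 .
\]
Let $B=e^{\kappa X}S^re^{-\kappa X}-S^r$. By \eqref{kap}, $\|B-i\kappa J^r\|\le\sigma\kappa/4$, so $\|B\|\le(\m+1)\kappa$. For small $\kappa$, the Dyson series gives
\[
\|e^{\pm it_0(H^r+B)}\|\le1+\frac{\sigma\kappa t_0}{2}+C\kappa^2t_0^2\le e^{\sigma\kappa t_0},
\]
and $\|e^{-it(H^r+B)}\|\le2$ for $|t|\le t_0$. By the group property, $\|e^{-it(H^r+B)}\|\le2e^{\sigma\kappa|t|}$ for all $t$. Expanding both groups in Dyson series around the diagonal potential, we see that
\[
e^{-it(H^r+B)}(m,n)=e^{\kappa(m-n)}e^{-itH^r}(m,n).
\]
This proves the bound for $m\ge n$. The other case follows by taking adjoints.
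\end{proof}

\begin{proof}[Proof of Theorem \ref{lyap}]
Here $S=\Delta$. Take $\sigma=\min(\frac12,\frac{\gamma}{8\pi})$, fix a small $\kappa$ to which Lemma \ref{CTl} applies, and let $\eta=2\sigma\kappa$. For $z=E+i\eta$,
\[
u(n):=(H-z)^{-1}(n,0)=i\int_0^\infty e^{itz}e^{-itH}(n,0)\,dt
\]
satisfies $|u(n)|\le Ce^{-\kappa|n|}$. It solves $(Hu)(n)=zu(n)$ for $n\ge1$, and $u(0)\ne0$. The transfer matrices have determinant one, so $L(E+i\eta)\ge\kappa$.

We use the Thouless formula $L(z)=\int\log|z-E'|\,d\mathcal N(E')$, where $\mathcal N$ is the integrated density of states. It holds for all $z\in\mathbb C$ when $\log(1+|v|)$ is integrable \cite{CL}. By Lemma \ref{gap}, $\mathcal N$ is Lipschitz with constant $2/\gamma$. Hence
\[
L(E+i\eta)-L(E)\le\frac1\gamma\int_\R\log\Big(1+\frac{\eta^2}{y^2}\Big)dy=\frac{2\pi\eta}{\gamma}\le\frac\kappa2 .
\]
Thus $L(E)\ge\kappa/2$ for every $E\in\R$.
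\end{proof}

From now on we assume (E) or (P).

\begin{defn}
Let $R\ge1$ be an integer, $q>10R$ a denominator and $0<\delta<1$. The triple $(R,q,\delta)$ is \emph{confining} if there is an integer $r\le R$ such that $T(r)\le\delta$ and, for all $x$,
\begin{equation}\label{conf}
|e^{-itH^r}(m,n)|\le\delta^2q^{-4}\qquad\text{for }|m-n|\ge R,\quad|t|\le\frac6g=\frac{12q}{\gamma}.
\end{equation}
\end{defn}

\begin{lem}\label{first}
Fix $0<\xi<\frac1{10}$. For all large $q$, the triple $(\lfloor\xi q\rfloor,q,\delta)$ is confining, with $\delta=e^{-cq}$ in case {\rm(E)} and $\delta=Cq^{-s}$ in case {\rm(P)}. The constants depend on $\xi$.
\end{lem}

\begin{proof}
We use Lemma \ref{CTl} with $\sigma=\min(\frac12,\frac{\xi\gamma}{48})$. Whenever it applies and $q$ is large, it bounds the left side of \eqref{conf} by $2e^{-\kappa\xi q/2}$. In case (E), it suffices to take $r=\lfloor\xi q\rfloor$ and a small fixed $\kappa$.

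In case (P), let $s_1=\min(s,2)>1$ and $N=2(2s+5)/\xi$. Choose $0<\xi_1\le\xi$ with $N\xi_1<s_1-1$, and put
\[
\kappa=\frac{N\log q}{q},\qquad r=\lfloor\xi_1q\rfloor .
\]
For $y\geq0$ we have $e^y-1-y\le y^{s_1}e^y$. So the left side of \eqref{kap} is at most $C\kappa^{s_1}q^{N\xi_1}=o(\kappa)$, and Lemma \ref{CTl} applies for large $q$. Finally, $T(r)\le Cq^{-s}$ and $2e^{-\kappa\xi q/2}=2q^{-2s-5}$.
\end{proof}

We abbreviate $\chi_L=\chi_{[-L,L]}$. Given a confining triple, choose an interval $\Lambda\supset[-5R,5R]$ of $q$ integers, and define on $\ell^2(\Lambda)\subset\ell^2(\Z)$
\[
H_\Lambda(n,n')=v(x+n\omega)\delta_{nn'}+\sum_{|l|\le r,\ l\equiv n-n'\ ({\rm mod}\ q)}a_l .
\]
Operators on $\ell^2(\Lambda)$ are extended by zero. The matrix $H_\Lambda$ differs from $\chi_\Lambda H^r\chi_\Lambda$ only in corner entries, for which $|n|,|n'|>4R$. In particular,
\begin{equation}\label{agree}
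H_\Lambda\chi_{4R}=H^r\chi_{4R}.
\end{equation}

\begin{lem}\label{proj}
If $(R,q,\delta)$ is confining, then $H_\Lambda$ has a spectral projection $P$ such that
\begin{equation}\label{P}
\|(1-P)\chi_{2R}\|+\|(1-\chi_{3R})P\|\le C\delta,\qquad C=C(\gamma,S).
\end{equation}
\end{lem}

\begin{proof}
Let $|n|\le2R$, $t_1=6/g$ and $u(t)=\chi_{4R}e^{-itH^r}e_n$. By \eqref{agree},
\[
iu'-H_\Lambda u=[\chi_{4R},S^r]e^{-itH^r}e_n .
\]
The commutator involves only sites with $3R<|m|\le5R$. By \eqref{conf}, the right side has norm at most $C\delta^2q^{-7/2}$ for $|t|\le t_1$. Duhamel's formula and \eqref{conf} give
\begin{equation}\label{ringprop}
|e^{-itH_\Lambda}(m,n)|\le C\delta^2q^{-5/2},\qquad m\in\Lambda,\ |m|>3R,\ |t|\le t_1 .
\end{equation}

Let $\lambda_j$ and $f_j$ be the eigenvalues and normalized eigenvectors of $H_\Lambda$. We use Ingham's argument \cite{I}. For any coefficients $c_j$,
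\[
\frac1{t_1}\int_{-t_1}^{t_1}\Big(1-\frac{|t|}{t_1}\Big)\Big|\sum_jc_je^{-it\lambda_j}\Big|^2dt=\sum_{j,j'}\bar c_jc_{j'}\,\mathrm{sinc}^2\frac{t_1(\lambda_j-\lambda_{j'})}{2},
\]
where $\mathrm{sinc}\,y=\sin y/y$. By Lemma \ref{gap}, the off-diagonal weights are at most $\frac19|j-j'|^{-2}$. So the right side is at least $\frac12\sum|c_j|^2$. With $c_j=f_j(m)\overline{f_j(n)}$, \eqref{ringprop} yields $|f_j(m)f_j(n)|\le C\delta^2q^{-5/2}$. Hence
\[
\|\chi_{2R}f_j\|\,\|(1-\chi_{3R})f_j\|\le C\delta^2q^{-1}.
\]
Let $P$ project on the span of those $f_j$ with $\|\chi_{2R}f_j\|>\delta q^{-1/2}$. These satisfy $\|(1-\chi_{3R})f_j\|\le C\delta q^{-1/2}$. So \eqref{P} holds even for the Hilbert--Schmidt norms.
\end{proof}

\section{Almost invariant cuts}

In this section we modify the indicator $\Theta=\chi_{(0,\infty)}$ so that it almost commutes with $H=H(x)$. A \emph{cut of radius} $R$ is a self-adjoint operator $A$ such that
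\[
A-\Theta=\chi_R(A-\Theta)\chi_R .
\]
A cut preserves the domain of $H$, and $[H,A]$ is bounded. The operator $\Theta$ is a cut of every radius, with $\|[H,\Theta]\|\le2\|S\|$.

\begin{lem}\label{cut}
Let $(R,q,\delta)$ be confining. Let $A$ be a cut of radius $R$ with $\|A\|\le4$ and $\|[H,A]\|\le1+2\|S\|$. Then there is a cut $A'$ of radius $4R$ such that
\[
\|[H,A']\|\le C\delta,\qquad\|A'-A\|\le\min\big\{2\|A\|,\ Cq(\|[H,A]\|+\delta)\big\},
\]
where $C=C(\gamma,S)$.
\end{lem}

\begin{proof}
Let $Q=[H^r,A]$. Then $Q=\chi_{2R}Q\chi_{2R}$ and $\|Q-[H,A]\|\le8\delta$. Since $A$ commutes with $\chi_\Lambda$, we have $[H_\Lambda,A]=Q+Q'$, where $Q'$ comes from the corner entries. Thus $\|Q'\|\le C$ and $Q'\chi_{4R}=0$. Take $P$ from Lemma \ref{proj}. By \eqref{P},
\begin{equation}\label{PAP}
[H_\Lambda,PAP]=P(Q+Q')P=Q+O(\delta)
\end{equation}
in operator norm.

Let $Y$ be the off-diagonal part of $PAP$ in the eigenbasis of $H_\Lambda$. Then $Y=Y^*=PYP$, $\|Y\|\le2\|A\|$ and $[H_\Lambda,Y]=[H_\Lambda,PAP]$. By Lemma \ref{gap} and \eqref{zeta},
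\[
Y=\int g\zeta(gt)\big(PAP-e^{itH_\Lambda}PAPe^{-itH_\Lambda}\big)dt .
\]
Together with \eqref{PAP}, this gives
\[
\|Y\|\le Cg^{-1}\|[H_\Lambda,PAP]\|\le Cq(\|[H,A]\|+\delta).
\]

Put $\chi=\chi_{4R}$ and $A'=A-\chi Y\chi$. By \eqref{agree},
\[
[H^r,\chi Y\chi]=\chi[H_\Lambda,Y]\chi+[S^r,\chi]Y\chi+\chi Y[S^r,\chi].
\]
The first term is $Q+O(\delta)$. The other two are $O(\delta)$ by \eqref{P}, because $[S^r,\chi]\chi_{3R}=0$. Hence $[H^r,A']=O(\delta)$. As $T(r)\le\delta$, also $[H,A']=O(\delta)$.
\end{proof}

Lemma \ref{first} concerns only lengths comparable to a denominator. By placing many cuts in a row, we can reach all lengths.

\begin{prop}\label{all}
Let $q(R)$ be the smallest denominator greater than $10R$. For all large $R$, the triple $(R,q(R),\delta(R))$ is confining, with $\delta(R)=e^{-cR}$ in case {\rm(E)} and $\delta(R)=CR^{-s}$ in case {\rm(P)}.
\end{prop}

\begin{proof}
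Let $q=q(R)$, and let $\bar q\le10R$ be the preceding denominator. Since $\|\bar q\omega\|<1/q$, our assumptions give
\begin{equation}\label{growth}
q=e^{o(\bar q)}\ \text{ in case (E)},\qquad q\le C\bar q^{\,\tau}\ \text{ in case (P)}.
\end{equation}
We will choose a constant $\xi$, a number $\mu>0$ and integers $\ell,M,r$ such that
\begin{equation}\label{param}
4\lfloor\xi\bar q\rfloor\le\ell\le r\le R,\qquad5\ell(M+1)\le R .
\end{equation}
Apply Lemma \ref{first} at the scale $\bar q$, and then Lemma \ref{cut} with $A=\Theta$. For every phase we get a cut of radius $\ell$ and norm at most $3$, whose commutator with $H$ has norm at most $\bar\delta$. Here $\bar\delta=e^{-c\bar q}$ or $\bar\delta=C\bar q^{\,-s}$, with constants depending on $\xi$, and $T(\ell)\le\bar\delta$.

By covariance we may center such a cut at any site. Let $A_j$ be centered at $5\ell j$, and let
\[
W=\sum_{j=1}^MA_j,\qquad W_0=\sum_{j=1}^M\chi_{(5\ell j,\infty)},\qquad I_j=[5\ell j-2\ell,5\ell j+2\ell].
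\]
The intervals $I_j$ are disjoint. The operator $W$ equals $j-1+A_j$ on the invariant subspace $\ell^2(I_j)$, and it equals $W_0$ outside $\bigcup I_j$. The commutator $[A_j,H^\ell]$ acts in $\ell^2(I_j)$ and has norm at most $7\bar\delta$. Therefore $\|e^{\mu W}[W,H^\ell]e^{-\mu W}\|\le7\bar\delta e^{6\mu}$ for all $\mu\geq0$. Integrating in $\mu$, we get
\[
\|e^{\mu W}H^\ell e^{-\mu W}-H^\ell\|\le2\bar\delta e^{6\mu}.
\]
For the longer hops, note that $e^{\mu W}e^{-\mu W_0}$ and its inverse have norm at most $e^{4\mu}$, and that $|W_0(n+l)-W_0(n)|\le1+|l|/(5\ell)$. So for $|l|>\ell$, the shift by $l$ conjugated by $e^{\mu W}$ has norm at most $e^{10\mu|l|/\ell}$. Altogether,
\[
\|e^{\mu W}H^re^{-\mu W}-H^r\|\le b:=2\bar\delta e^{6\mu}+2\sum_{\ell<|l|\le r}|a_l|e^{10\mu|l|/\ell}.
\]
It follows that $\|e^{\mu W}e^{-itH^r}e^{-\mu W}\|\le e^{b|t|}$. Now $We_0=0$, and $We_m=Me_m$ for $m\ge R$. Using covariance and adjoints, we obtain
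\begin{equation}\label{many}
|e^{-itH^r}(m,n)|\le e^{b|t|-\mu M},\qquad|m-n|\ge R .
\end{equation}

In case (E), take
\[
\xi=\tfrac1{4000},\qquad\ell=4\lfloor\xi\bar q\rfloor,\qquad r=R,\qquad M=\Big\lfloor\frac R{5\ell}\Big\rfloor-1,\qquad\mu=c_1\ell .
\]
Then $\ell\le R/100$, so \eqref{param} holds and $M\ge R/(10\ell)$. If the constant $c_1>0$ is small, then $b\le e^{-c\bar q}$ for large $R$. By \eqref{growth}, $b|t|\le1$ for $|t|\le12q/\gamma$. So the right side of \eqref{many} is at most $e^{1-c_1R/10}$. Since $q=e^{o(R)}$ and $T(R)\le Ce^{-\rho R}$, the claim follows.

In case (P), fix $M$ with $(s-\tau)M\ge12\tau(2s+5)$, and take
\[
\xi=\frac1{400(M+1)},\qquad\ell=r=\Big\lfloor\frac R{5(M+1)}\Big\rfloor,\qquad e^{6\mu}=\bar q^{\,(s-\tau)/2}.
\]
For large $R$, \eqref{param} holds, and \eqref{growth} gives $b|t|\le C\bar q^{\,(\tau-s)/2}\le1$ for $|t|\le12q/\gamma$. The right side of \eqref{many} is then at most
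\[
e\,\bar q^{\,-\tau(2s+5)}\le Cq^{-2s-5}\le R^{-2s}q^{-4}.
\]
Since $T(r)\le CR^{-s}$, the proof is complete.
\end{proof}

\section{Proof of Anderson localization}

We now iterate Lemma \ref{cut} to obtain an operator which commutes with $H=H(x)$ exactly.

\begin{proof}[Proof of Theorem \ref{main}]
Let $R_0$ be a large integer, $R_j=4^jR_0$ and $A_0=\Theta$. Given a cut $A_j$ of radius $R_j$, let $A_{j+1}$ be the cut provided by Lemma \ref{cut} for the triple $(R_j,q(R_j),\delta(R_j))$ of Proposition \ref{all}. Then $\|A_1\|\le3$ and, for $j\ge1$,
\[
\|[H,A_j]\|\le C\delta(R_{j-1}),\qquad\|A_{j+1}-A_j\|\le Cq(R_j)\delta(R_{j-1}).
\]
By \eqref{growth}, $q(R)=e^{o(R)}$ in case (E) and $q(R)\le CR^\tau$ in case (P). So, with suitable constants in $D$,
\[
\sum_{j\ge1}Cq(R_j)\delta(R_{j-1})\le D(R_0).
\]
For large $R_0$ it follows inductively that $\|A_j\|\le4$ and $\|[H,A_j]\|\le1$ for $j\geq1$, so Lemma \ref{cut} applies at every step. The cuts converge in norm to a self-adjoint operator $A_\infty$ with
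\begin{equation}\label{limit}
\|A_\infty-A_1\|\le D(R_0).
\end{equation}
Since $\|[e^{itH},A_j]\|\le|t|\|[H,A_j]\|\to0$, the operator $A_\infty$ commutes with all bounded Borel functions of $H$.

Let $\chi_-$ and $\chi_+$ be the indicators of $n<-4R_0$ and $n>4R_0$. Then $\chi_-A_1=0$ and $A_1\chi_+=\chi_+$. Hence
\[
\chi_-F(H)\chi_+=\chi_-[F(H),A_1]\chi_+=\chi_-[F(H),A_1-A_\infty]\chi_+ .
\]
By \eqref{limit}, this has norm at most $2D(R_0)$. Using covariance and adjusting the constants in $D$, we obtain (i).

By (i) and its adjoint, each orbit $\{e^{-itH}e_n:t\in\R\}$ is precompact. By the RAGE theorem, $H$ has pure point spectrum.

To prove simplicity, take $H_\Lambda$ and $P$ from Lemma \ref{proj} for the triple $(R,q(R),\delta(R))$. The operator $(H_\Lambda-H)\chi_\Lambda$ is bounded by a constant, since the potentials cancel. So \eqref{agree} and \eqref{P} give $\|(H_\Lambda-H)P\|\le C\delta(R)$. If $H\psi=E\psi$, then
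\[
\|(H_\Lambda-E)P\psi\|=\|P(H_\Lambda-H)\psi\|\le C\delta(R)\|\psi\|,
\]
and $P\psi\to\psi$ as $R\to\infty$ by \eqref{P}. If $E$ were a multiple eigenvalue, then for large $R$ the matrix $H_\Lambda$ would have two eigenvalues within $C\delta(R)$ of $E$. Since $q(R)\delta(R)\to0$, this contradicts Lemma \ref{gap}.

Let $\psi$ be a normalized eigenfunction with eigenvalue $E$. Taking $F=1_{\{E\}}$ in (i), we get
\[
\|\chi_{(-\infty,n]}\psi\|\,\|\chi_{[n+R,\infty)}\psi\|\le D(R)\qquad\text{for all }n.
\]
Choose a median $n(\psi)\in\Z$ of the probability distribution $|\psi|^2$, and call it the center of $\psi$. Then
\begin{equation}\label{median}
\Big(\sum_{|m-n(\psi)|\ge R}|\psi(m)|^2\Big)^{1/2}\le2D(R).
\end{equation}

It remains to label the eigenfunctions. Fix $R_0$ so that the left side of \eqref{limit} is at most $\frac1{20}$ for all phases. Let $A_1^{(m)}$ and $A_\infty^{(m)}$ be the corresponding operators centered at $m$. For $m<n$, the operator $B=A_\infty^{(m)}-A_\infty^{(n)}$ commutes with $H$, so it is diagonal in the eigenbasis. It lies within $\frac1{10}$ of $A_1^{(m)}-A_1^{(n)}$. The latter differs from $\chi_{(m,n]}$ by an operator of norm at most $7$ which acts on the sites within $4R_0$ of $m$ or $n$.

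By the min-max principle, $B$ has $n-m+O(1)$ eigenvalues greater than $\frac12$. By \eqref{median}, if $n(\psi)$ is farther than a large constant from both $m$ and $n$, then
\[
|\la\psi,B\psi\ra-1_{(m,n]}(n(\psi))|\le\tfrac14 .
\]
So $[m+C,n-C]$ contains at most $n-m+O(1)$ centers, and $[m-C,n+C]$ contains at least $n-m-O(1)$ centers. Thus every interval $I$ contains $|I|+O(1)$ centers, counted with multiplicity. List the eigenfunctions in the order of their centers, with $\psi_0$ the first one whose center is nonnegative. Then $|n(\psi_n)-n|\le C$. After a last adjustment of the constants, \eqref{ule} follows from \eqref{median}.
\end{proof}

Finally, we show that the threshold $s=\tau$ cannot be lowered, even for the Maryland potential. We use the reduction to a cohomological equation from \cite{GFP,FP}. For every $\tau>1$, frequencies as below are obtained by prescribing the continued fraction expansion.

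\begin{prop}\label{sharp}
Let $1\le s<\tau$. Assume that $\|k\omega\|\ge c|k|^{-\tau}$ for all $k\neq0$, and that $\|k\omega\|\le k^{-\tau}$ for infinitely many $k>0$. Then there is a real $\phi$ with $\sum|l|^s|\hat\phi(l)|<\infty$ such that $\tan\pi(x+n\omega-\frac12)\delta_{nn'}+S_\phi$ has no eigenvalues for any admissible $x$.
\end{prop}

\begin{proof}
Fix $s<s'<\tau$. We choose a rapidly increasing sequence $k_j$ with $\|k_j\omega\|\le k_j^{-\tau}$, and put
\[
N_j=k_j\lceil k_j^{s'-1}\rceil,\qquad\phi(\theta)=\sum_j\frac2{N_j}\cos2\pi k_j\theta .
\]
Then $\|N_j\omega\|\le N_j\|k_j\omega\|\to0$. By rapid growth, $\sum k_j^s/N_j<\infty$ and $N_j\sum_{j'>j}N_{j'}^{-1}\to0$. Let $\phi_j$ be the sum of the terms of index less than $j$, and $h_j=\arctan(\phi_j-E)$. Since $h_j$ is analytic and $\omega$ is Diophantine, $h_j-\int h_j$ is the coboundary of a Lipschitz function, with a bound uniform in $|E|\le j$. So we can also choose $k_j$ so large that $\sum_{0\le n<N_j}h_j(\theta-n\omega)$ is within $1/j$ of a constant for every $|E|\le j$.

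Fix $E$, and put $h=\arctan(\phi-E)$ and $w=(1+(\phi-E)^2)^{-1}$. By Taylor's formula,
\[
h(\theta)=h_j(\theta)+2N_j^{-1}w(\theta)\cos2\pi k_j\theta+o(N_j^{-1})
\]
uniformly in $\theta$. Using $N_j\|k_j\omega\|\to0$ and unique ergodicity, we get
\begin{equation}\label{birk}
\sum_{0\le n<N_j}h(\theta-n\omega)=\mathrm{const}_j+2\bar w\cos2\pi k_j\theta+o(1),\qquad\bar w=\int_\T w>0 .
\end{equation}

Suppose $H\psi=E\psi$ with $\psi\ne0$. Let $V$ be the potential, $u=(1+iV)\psi\in\ell^2$ and $\hat u(\theta)=\sum u(n)e^{2\pi in\theta}$. We have $(1-iV(n))\psi(n)=-e^{-2\pi i(x+n\omega)}u(n)$ and $\widehat{V\psi}=(E-\phi)\hat\psi$. Hence
\[
\hat u(\theta-\omega)=-e^{2\pi ix}e^{2ih(\theta)}\hat u(\theta).
\]
So $|\hat u|$ is a nonzero constant, and $\int\hat u(\theta-N_j\omega)/\hat u(\theta)\,d\theta\to1$ because $\|N_j\omega\|\to0$. But by \eqref{birk}, the modulus of this integral tends to $|\int e^{4i\bar w\cos2\pi\theta}d\theta|<1$. This is a contradiction.
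\end{proof}

\begin{thebibliography}{99}

\bibitem{BLS}
J.~Bellissard, R.~Lima and E.~Scoppola.
Localization in $\nu$-dimensional incommensurate structures.
{\em Comm. Math. Phys.}, 88:465--477, 1983.

\bibitem{B05}
J.~Bourgain.
{\em Green's function estimates for lattice Schr\"odinger operators and applications}.
Annals of Mathematics Studies 158, Princeton University Press, 2005.

\bibitem{BG}
J.~Bourgain and M.~Goldstein.
On nonperturbative localization with quasi-periodic potential.
{\em Ann. of Math. (2)}, 152:835--879, 2000.

\bibitem{Cao}
H.~Cao.
Arithmetic localization for quasiperiodic long-range operators with monotone potentials.
arXiv:2610.39448, 2026.

\bibitem{CSW}
H.~Cao, Y.~Shi and P.~Wang.
Localization for Lipschitz monotone quasi-periodic operators with power-law hopping.
arXiv:2611.17799, 2026.

\bibitem{CSZ}
H.~Cao, Y.~Shi and Z.~Zhang.
Localization for Lipschitz monotone quasi-periodic Schr\"odinger operators on $\Z^d$ via Rellich functions analysis.
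{\em Comm. Math. Phys.}, 2025.

\bibitem{CL}
R.~Carmona and J.~Lacroix.
{\em Spectral theory of random Schr\"odinger operators}.
Birkh\"auser, Boston, 1990.

\bibitem{CT}
J.~M.~Combes and L.~Thomas.
Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.
{\em Comm. Math. Phys.}, 34:251--270, 1973.

\bibitem{DK}
D.~Damanik and R.~Killip.
Ergodic potentials with a discontinuous sampling function are non-deterministic.
{\em Math. Res. Lett.}, 12:187--192, 2005.

\bibitem{ET}
J.~T.~Edwards and D.~J.~Thouless.
Numerical studies of localization in disordered systems.
{\em J. Phys. C}, 5:807--820, 1972.

\bibitem{FP}
A.~Figotin and L.~Pastur.
An exactly solvable model of a multidimensional incommensurate structure.
{\em Comm. Math. Phys.}, 95:401--425, 1984.

\bibitem{GFP}
D.~Grempel, S.~Fishman and R.~Prange.
Localization in an incommensurate potential: an exactly solvable model.
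{\em Phys. Rev. Lett.}, 49:833--836, 1982.

\bibitem{I}
A.~E.~Ingham.
Some trigonometrical inequalities with applications to the theory of series.
{\em Math. Z.}, 41:367--379, 1936.

\bibitem{JK19}
S.~Jitomirskaya and I.~Kachkovskiy.
All couplings localization for quasiperiodic operators with monotone potentials.
{\em J. Eur. Math. Soc.}, 21:777--795, 2019.

\bibitem{JK24}
S.~Jitomirskaya and I.~Kachkovskiy.
Sharp arithmetic localization for quasiperiodic operators with monotone potentials.
arXiv:2407.00703, 2024.

\bibitem{JLS}
S.~Jitomirskaya, N.~Levi and T.~Stoiber.
(Sharp arithmetic) localization beyond transversality.
arXiv:2610.17139, 2026.

\bibitem{JL}
S.~Jitomirskaya and W.~Liu.
Arithmetic spectral transitions for the Maryland model.
{\em Comm. Pure Appl. Math.}, 70:1025--1051, 2017.

\bibitem{K}
I.~Kachkovskiy.
Localization for quasiperiodic operators with unbounded monotone potentials.
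{\em J. Funct. Anal.}, 277:3467--3490, 2019.

\bibitem{KPS}
I.~Kachkovskiy, L.~Parnovski and R.~Shterenberg.
Convergence of perturbation series for unbounded monotone quasiperiodic operators.
{\em Adv. Math.}, 409:108647, 2022.

\bibitem{SY}
J.~Shi and X.~Yuan.
Anderson localization for the Maryland model with long range interactions.
arXiv:1909.06542, 2019.

\bibitem{Sh}
Y.~Shi.
Localization for almost-periodic operators with power-law long-range hopping: a Nash--Moser iteration type reducibility approach.
{\em Comm. Math. Phys.}, 402, 2023.

\bibitem{Si}
B.~Simon.
Almost periodic Schr\"odinger operators. IV. The Maryland model.
{\em Ann. Physics}, 159:157--183, 1985.

\bibitem{SS}
B.~Simon and T.~Spencer.
Trace class perturbations and the absence of absolutely continuous spectra.
{\em Comm. Math. Phys.}, 125:113--125, 1989.

\end{thebibliography}
\end{document}
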